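\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\title{Sharp Numerical Bounds for Irregular Canonical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A complex projective variety $X$ of dimension $n$ is called \emph{canonical} when the canonical system of a smooth model maps it birationally onto its image. The symbols $p_g$, $q$, $h^{2,0}$ and $\vol(X)$ refer to a smooth model, so that $\vol(X)=K_X^n$ if $X$ is minimal. A \emph{pencil of genus $b$} is a morphism with connected fibres from a smooth model onto a curve of genus $b$.

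By a theorem of Harris \cite{H}, a canonical variety has $p_g\ge n+2$, and the degree $d$ of its canonical image satisfies
\begin{equation}\label{harris}
\vol(X)\ \ge\ d\ \ge\ (n+1)(p_g-n-1)+2 .
\end{equation}
We determine how this bound grows with the irregularity.

For minimal canonical surfaces the classical result is $K^2\ge 3p_g+q-7$ (see \cite{De}). Barja \cite{Ba1} showed that it is strict if $q>0$ and $p_g\ge6$, and Mendes Lopes, Pardini and Pirola \cite{MPP} sharpened it for $q\ge 6$. If the Albanese image is a curve, Konno \cite{Ko} proved $K^2\ge 3p_g+7q-7$. If it is a surface, the recent bound $K^2\ge4p_g-4$ of Du, Ling and L\"u \cite{DLL} gives $K^2\ge 3p_g+2q-7$. Barja suggested that the true coefficient of $q$ is $7$. We prove that it is, although the constant term has to change. \emph{Every minimal canonical surface satisfies}
$$K^2\ \ge\ 3p_g+7q-37,$$
\emph{and equality occurs for every $q\ge6$} (Theorem \ref{surf}).

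For minimal Gorenstein canonical threefolds, the best bound we know of is Barja's $K^3\ge 4p_g+6q-32$ \cite{Ba1}. We prove $K^3\ge 4p_g+14q-58$ for all $q$, and the sharp inequality
$$K^3\ \ge\ 4p_g+14q-30$$
for $q\ge11$ (Theorem \ref{three}). In any dimension $n\ge3$, with no Gorenstein hypothesis, we obtain the sharp inequality
$$\vol(X)\ \ge\ (n+1)p_g+(n^2+2n-1)q-2n(n+2)$$
for $q\ge 12n^5$, and we describe the equality case (Theorem \ref{high}). So the coefficient of $q$ is optimal in every dimension. For $n\ge 3$ the optimal constant for small $q$ remains open; for Gorenstein threefolds the open range is $3\le q\le10$.

The main tool is a quadratic Castelnuovo--de Franchis inequality: if $q\ge3$ and there is no pencil of genus at least $q/2$, then
$$h^{2,0}>q^2/4$$
(Theorem \ref{cdf}). The classical bound, in the absence of pencils of genus at least $2$, is $h^{2,0}\ge 2q-3$, and Du and Ling \cite{DL1} have just shown that it is strict for surfaces with $q\ge6$. The refinements in \cite{LP} and \cite{GA} are also linear in $q$ in each dimension. Varieties with a pencil are handled by a relative form of (\ref{harris}), proved in the Appendix. For surfaces with $6\le q\le 39$ we also use the main theorem of the preprint \cite{DL2}.

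\section{A general inequality}

Call a subspace of $H^0(\Omega^1_X)$ \emph{isotropic} if the wedge product vanishes on it. By the Castelnuovo--de Franchis theorem (see \cite{Ca}), the maximal isotropic subspaces of dimension $b\ge2$ are the spaces $f^*H^0(\omega_B)$, where $f:X\to B$ is a pencil of genus $b$. There are at most countably many of them.

\begin{theorem}\label{cdf}
Let $X$ be a smooth projective variety with $q\ge3$ and with no pencil of genus $\ge q/2$. Then the map $\bigwedge^2H^0(\Omega_X^1)\to H^0(\Omega_X^2)$ has rank greater than $q^2/4$.
\end{theorem}

The proof starts with a normalization in the manner of Kempf and Ness \cite{KN}. Estimating a rank after such a normalization is an idea familiar from Forster's work \cite{Fo}.

\begin{proof}
The hypothesis forces $\dim X\ge2$. Restriction to a general complete intersection surface is bijective on $1$-forms and injective on $2$-forms. So we may assume that $X$ is a surface. Put $V=H^0(\Omega^1_X)$. Every isotropic subspace of $V$ has dimension less than $q/2$.

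For a basis $\omega_1,\dots,\omega_q$ of $V$ put
$$R_{ij,kl}=\int_X\omega_i\wedge\omega_j\wedge\bar\omega_k\wedge\bar\omega_l .$$
This is the Gram matrix of the $q^2$ forms $\omega_i\wedge\omega_j$. It is hermitian and positive semidefinite, and its rank is the one to be estimated.

\medskip\noindent\textbf{Claim 1.} \emph{There is a basis such that $\sum_jR_{ij,kj}=\delta_{ik}$.}

\smallskip
Fix an auxiliary hermitian metric on $V$. We minimize $\tr R=\sum\|\omega_i\wedge\omega_j\|^2$ among bases with Gram determinant $1$. Unitary changes of basis preserve $\tr R$. So the terms of a minimizing sequence can be written as $\omega_i=t_ie_i$, with $(e_i)$ orthonormal, $t_1\ge\dots\ge t_q>0$ and $\prod t_i=1$. We may assume that $e_i\to e_i^\infty$.

Let $m$ be the largest integer such that $e_1^\infty\wedge e_i^\infty=0$ for all $i\le m$. These $m$ forms span an isotropic subspace, so $2m<q$. Since $e_1^\infty\wedge e_{m+1}^\infty\neq0$, the product $t_1t_{m+1}$ is bounded by a constant $c$. Then
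$$1\le t_1^mt_{m+1}^{q-m}\le c^{q-m}t_1^{2m-q}.$$
Hence $t_1$ is bounded and the minimum is attained.

At a minimum, differentiate along $\exp(ta)$ with $a$ hermitian and traceless. This shows that the hermitian matrix $(\sum_jR_{ij,kj})_{ik}$ is orthogonal to all such $a$, so it is scalar. It is nonzero, and rescaling proves the Claim.

\medskip
From now on $V$ carries the metric that makes this basis orthonormal. Claim 1 then holds for every orthonormal basis. In $H^{1,1}(X)$ put
$$\gamma_{ik}=[\sqrt{-1}\,\omega_i\wedge\bar\omega_k],\qquad \Theta=\sum_i\gamma_{ii}.$$
We have
$$\gamma_{ik}\cdot\gamma_{jl}=R_{ij,kl},\qquad \Theta\cdot\gamma_{ik}=\delta_{ik},\qquad \Theta^2=\tr R=q .$$
Locally write $\omega_i\wedge\omega_j=\xi_{ij}\,dz_1\wedge dz_2$, and regard $\xi=(\xi_{ij})$ as a column vector. Then $R=\int\xi\xi^*\,dv$, where $dv=dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2$.

Let $p$ be a point with $\xi(p)\ne0$. Let $\Pi_p\subset V$ be the plane orthogonal to the forms that vanish at $p$. Call an orthonormal basis \emph{adapted} to $p$ if $\omega_1,\omega_2$ span $\Pi_p$, and in such a basis put $\alpha_p=\gamma_{11}+\gamma_{22}$. The only nonzero entries of $\xi(p)$ are $\xi_{12}=-\xi_{21}$. Therefore, at $p$,
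$$\xi^*R\,\xi=2R_{12,12}\,|\xi|^2=\alpha_p^2\,|\xi|^2 ,$$
and the two outer terms do not depend on the orthonormal basis. The Hodge index theorem gives $\alpha_p^2\le(\alpha_p\cdot\Theta)^2/\Theta^2=4/q$. Hence
\begin{equation}\label{four}
\tr R^2=\int\xi^*R\,\xi\,dv\le\frac4q\tr R=4 .
\end{equation}
Since $\rk R\ge(\tr R)^2/\tr R^2$, it remains to show that (\ref{four}) is strict.

Suppose that equality holds. Then $\alpha_p=\frac2q\Theta$ whenever $\xi(p)\neq0$.

\medskip\noindent\textbf{Claim 2.} \emph{Each plane $\Pi_p$ has a nonzero vector lying in an isotropic subspace of dimension at least $2$.}

\smallskip
For $p,p'$ in a coordinate polydisc consider the class
$$\beta(p,p')=\sum_{i,k,m}\overline{\xi_{im}(p)}\,\xi_{km}(p')\,\gamma_{ik}.$$
It does not depend on the orthonormal basis. It is holomorphic in $p'$ and antiholomorphic in $p$. On the diagonal it equals $\frac12|\xi(p)|^2\alpha_p\in\mathbb C\Theta$. By polarization, $\beta(p,p')\in\mathbb C\Theta$ for all $p,p'$.

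Fix $p$ and a basis adapted to it. We have shown that, near $p$,
\begin{equation}\label{polar}
\sum_k(\xi_{2k}\gamma_{1k}-\xi_{1k}\gamma_{2k})\in\mathbb C\Theta .
\end{equation}
For $a,b\in\{1,2\}$ put $C^{ab}=\frac q2(R_{aj,bl})_{j,l\ge3}$ and $\psi_a=(\xi_{aj})_{j\ge3}$. Intersecting $\alpha_p=\frac2q\Theta$ with $\gamma_{jl}$ gives $R_{1j,1l}+R_{2j,2l}=\frac2q\delta_{jl}$. Thus
$$C^{11}+C^{22}=I,\qquad R_{1j,12}=R_{2j,12}=0\quad(j\ge3).$$
Now intersect (\ref{polar}) with $\gamma_{jb}$, for $j\ge3$ and $b\le2$. The terms with $k\le2$ vanish, and we get $C^{1b}\psi_2=C^{2b}\psi_1$ for $b=1,2$. Together with $C^{11}+C^{22}=I$, this says that the block matrix $C=(C^{ab})$ fixes the vector $\psi=(\psi_1,\psi_2)$.

This is a system of linear relations among holomorphic $2$-forms, so it holds on all of $X$. As $C=\frac q2\int\psi\psi^*dv$, we get $C^2=C$, and so $\rk C=\tr C=q-2$. In other words, the kernel of the wedge map $\Pi_p\otimes\Pi_p^\perp\to H^0(\omega_X)$ has codimension $q-2$. Its projectivization therefore meets the Segre variety $\PP^1\times\PP^{q-3}$. This proves the Claim.

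\medskip
By countability, there are one pencil $f:X\to B$ and a Zariski dense set $Z\subset X$ such that $V_1=f^*H^0(\omega_B)$ meets $\Pi_p$ nontrivially for all $p\in Z$. For $p\in Z$ choose an orthonormal basis $x_p,y_p$ of $\Pi_p$ with $x_p\in V_1$.

The class of $\sqrt{-1}\,x_p\wedge\bar x_p$ is a multiple of the class of a fibre, and its product with $\Theta$ is $1$. So it does not depend on $p$. Since $\alpha_p$ is constant, neither does the class of $\sqrt{-1}\,y_p\wedge\bar y_p$. The latter has square zero, so $\|y_p\wedge y_{p'}\|^2=0$ for $p,p'\in Z$. Hence the $y_p$ span an isotropic subspace $V_2$.

A form orthogonal to $V_1+V_2$ vanishes on $Z$, so $V=V_1+V_2$. This is impossible, since both summands have dimension less than $q/2$.
\end{proof}

\begin{remark}
The product of two curves of genus $q/2$ has $h^{2,0}=q^2/4$, so the hypothesis cannot be weakened to allow pencils of genus $q/2$.
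\end{remark}

\section{Canonical surfaces}

We use the following results on a minimal surface of general type, where $\chi=p_g-q+1$.
\begin{itemize}
\item[(S1)] (Debarre \cite{De}.) If $q>0$, then $K^2\ge2p_g$. If the surface is canonical, then $K^2\ge3p_g+q-7$.
\item[(S2)] (Beauville, appendix to \cite{De}.) A canonical surface has $p_g\ge2q-3$. A pencil of genus $b$ with fibres of genus $g$ has $q\le b+g$, with equality only for a product.
\item[(S3)] (Pardini \cite{P}.) If the Albanese image is a surface, then $K^2\ge4\chi$.
\item[(S4)] (\cite[Theorem 1.1]{DL2}.) If the Albanese map is birational onto its image, then $K^2\ge6\chi+2q-6$. For $q\ge4$, equality holds only for a product of two curves, one of genus $2$.
\end{itemize}

\begin{theorem}\label{surf}
Let $S$ be a minimal canonical surface. Then:

{\rm (a)} $K_S^2\ge3p_g+7q-37$.

{\rm (b)} Equality holds for the product of two non-hyperelliptic curves, one of which has genus $3$. There is no other case of equality, except possibly with $(q,p_g,K_S^2)=(7,13,51)$.
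\end{theorem}

\begin{proof}
Put $D=K_S^2-3p_g-7q+37=K_S^2-3\chi-10(q-4)$. A product of non-hyperelliptic curves of genera $3$ and $b$ is canonical. It has $K^2=16(b-1)$, $p_g=3b$ and $q=b+3$, so $D=0$.

If $q\le5$, then (S1) gives $D\ge30-6q\ge0$. For $q=5$ we have $p_g\ge7$ by (S2), and the inequality is strict by \cite[Theorem 2.1]{Ba1}. So assume $q\ge6$.

\medskip\noindent\emph{Case 1. $S$ has a pencil $f$ of genus $b\ge3$.}

The general fibre is canonical, so its genus $g$ is at least $3$. We have $\deg f_*\omega_{S/B}=\chi-(b-1)(g-1)$, and Proposition \ref{slope} gives $K_S^2\ge3\chi+5(b-1)(g-1)$. Therefore
$$D\ge5(b-3)(g-3)+10(b+g-q).$$
By (S2) we get $D\ge0$, with equality only for the products in (b).

\medskip
In the remaining cases there is no pencil of genus $\ge3$. Then the Albanese image is a surface, and Theorem \ref{cdf} applies. Let $e$ be the degree of the Albanese map onto its image.

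\medskip\noindent\emph{Case 2. $e=1$.}

A product with a factor of genus $2$ is not canonical. So (S4) gives $K_S^2\ge6p_g-4q+1$, and hence
$$D\ge3p_g-11q+38,\qquad p_g\ge\lfloor q^2/4\rfloor+1 .$$
For $q=6,7,8,9$ this yields $D\ge2,0,1,2$ respectively. For $q\ge10$ it yields $D>\frac34q^2-11q+38>0$. Finally, $D=0$ forces $(q,p_g,K_S^2)=(7,13,51)$.

\medskip\noindent\emph{Case 3. $e\ge2$.}

Let $Y$ be the minimal model of the Albanese image. It has irregularity $q$ and no pencil of genus $\ge3$, so it is of general type by the classification of surfaces. Its Albanese map is birational onto its image. Theorem \ref{cdf} gives $p_g(Y)>q^2/4\ge3q-9$. Then (S4) gives $K_Y^2\ge6\chi(\cO_Y)$ and $K_Y^2\ge14q-54$. Also $K_S^2\ge eK_Y^2$.

If $e\ge3$, then (S3) gives $K_S^2-3\chi\ge\frac14K_S^2\ge\frac34K_Y^2$.

If $e=2$, then $S$ is birational to a double cover of $Y$ with some branch curve $\Delta$. The formulas for the canonical resolution (compare \cite[(2.6)]{DLL}) give
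$$K_S^2-4\chi\ge2\bigl(K_Y^2-4\chi(\cO_Y)\bigr)+K_Y\Delta+2\sum(m_i-1)\ge\tfrac23K_Y^2 ,$$
where the $m_i\ge1$ are the integer parts of half the multiplicities of the successive branch curves at the points blown up. Hence $K_S^2-3\chi=\frac14K_S^2+\frac34(K_S^2-4\chi)\ge K_Y^2$.

In both cases $D\ge\frac34(14q-54)-10(q-4)=\frac12(q-1)>0$.
\end{proof}

\begin{remark}
In Cases 2 and 3, Theorem \ref{cdf} and (S3) alone give $D>q^2/4-11q+41$. So (S4) is needed only for $6\le q\le39$.
\end{remark}

\section{Canonical threefolds}

For a canonical variety $X$ of dimension $n\ge3$ we put $c_n=n^2+2n-1$ and
\begin{equation}\label{defD}
D=\vol(X)-(n+1)p_g-c_nq+2n(n+2).
\end{equation}
We call $X$ an \emph{extremal product} if it is birational to $B\times F$, where $B$ is a non-hyperelliptic curve of genus $b\ge3$ and $F\subset\PP^n$ is a hypersurface of degree $n+2$ with canonical singularities. Such a variety is canonical. It has $q=b$, $p_g=(n+1)b$ and $\vol=2n(n+2)(b-1)$, so $D=0$.

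\begin{theorem}\label{three}
Let $T$ be a minimal Gorenstein canonical threefold. Then:

{\rm (a)} $K_T^3\ge4p_g+14q-58$.

{\rm (b)} If $q\le2$ or $q\ge11$, then $K_T^3\ge4p_g+14q-30$.

{\rm (c)} For $q\ge12$, equality holds in {\rm (b)} exactly for the extremal products.
\end{theorem}

\begin{proof}
Here $D=K_T^3-4p_g-14q+30$, and (a) says that $D\ge-28$.

\medskip\noindent\emph{Case 1. $T$ has a pencil of genus $b\ge2$.} (This case does not use the Gorenstein hypothesis.)

Let $F$ be a general fibre. Put $u=q-b\le q(F)$, $x=p_g(F)-4$ and $y=\vol(F)-3p_g(F)+7$. Corollary \ref{fib} gives
$$D\ge(14b-18)x+6(b-1)y-14u .$$
It also shows that if $u=0$, then $D\ge0$, with equality only for extremal products.

Assume $u>0$. The surface $F$ is canonical, so (S1) and (S2) give $y\ge u$ and $x\ge\max\{0,2u-7\}$. If $b\ge4$, then $D\ge4u>0$. If $b\le3$, then
$$D\ge10\max\{0,2u-7\}-8u\ge-24 .$$
The middle term is positive for $u\ge6$, hence for $q\ge9$.

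\medskip
From now on there is no pencil of genus $\ge2$. Put $h=h^{2,0}$ and $\chi=\chi(\omega_T)=p_g-h+q-1$. We start as Barja does. By Riemann--Roch, vanishing and \cite[Proposition 1.2]{Ba1},
\begin{equation}\label{rr}
\tfrac12K_T^3+3\chi=h^0(2K_T)\ge5p_g-10,\quad\text{that is,}\quad D\ge6h-20q+16 .
\end{equation}
If the Albanese dimension is $3$, then $K_T^3\ge12\chi$ (\cite{Ba2}, \cite{Z1}). If it is $2$ and the Albanese fibration has fibres of genus $g$, then $K_T^3\ge12\frac{g-1}{g+1}\chi$ (\cite{Z2}). Here $g\ge3$ because the general fibre is canonical, so $K_T^3\ge6\chi$. Substituting in (\ref{rr}), we get
\begin{equation}\label{sev}
D\ge\frac{a-1}5K_T^3-14q+22\qquad\text{if the Albanese dimension is }a\in\{2,3\}.
\end{equation}

\medskip\noindent\emph{Case 2. $q\le3$.}

By (\ref{harris}), $D\ge16-14q$. This is enough unless $q=2$. In that case the Albanese dimension is $2$. If $h\ge4$, then $D\ge0$ by (\ref{rr}). If $h\le3$, then $K_T^3\ge6\chi\ge6p_g-12$, so $D\ge2p_g-10\ge0$.

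\medskip\noindent\emph{Case 3. $q\ge4$ and $h\ge4q-10$.}

By (\ref{rr}), $D\ge4q-44$, which gives all three statements.

\medskip\noindent\emph{Case 4. $q\ge4$ and $h<4q-10$.}

The elements of rank at most $4$ in $\bigwedge^2H^0(\Omega^1)$ form a cone of dimension $4q-10$. So some nonzero one maps to zero in $H^0(\Omega^2)$ (compare \cite{GA}). It cannot have rank $2$, since there is no pencil of genus $\ge2$. Thus $\omega_1\wedge\omega_2+\omega_3\wedge\omega_4=0$ for four independent forms. All their triple products vanish, and they span no isotropic plane.

By the generalized Castelnuovo--de Franchis theorem \cite{Ca}, these forms are pulled back by a dominant map with connected fibres $T\dashrightarrow Y$ to a surface, which we take smooth and minimal. It has irregularity $q'\ge4$ and no pencil of genus $\ge2$. So it is of general type and its Albanese image is a surface. The general fibre is canonical, so its genus $g$ is at least $3$. Also $q\le q'+g$. Kawamata's product inequality for volumes \cite{Ka3} gives $K_T^3\ge3(2g-2)K_Y^2$.

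Put $m=K_Y^2$ if $q'=q$. Put $m=(g-1)K_Y^2$ if $q'<q$; in that case the Albanese dimension of $T$ is $3$. Either way, (\ref{sev}) gives
\begin{equation}\label{m}
D\ge\tfrac{12}5m-14q+22 .
\end{equation}
By (S1) and Theorem \ref{cdf}, $K_Y^2=4q'-6+k$ with $k\ge0$, and $k\ge2$ if $q'\ge6$.

If $q'=q$, then $m\ge4q-6$. Moreover (S3) and Theorem \ref{cdf} give $m>(q-2)^2\ge8q-32$.

If $q'<q$, then $m\ge20$ and, since $K_Y^2\ge10$,
$$m\ge2K_Y^2+10(g-3)\ge8q-36+2k+2(g-3).$$
For $q\ge11$ we have $q'\ge6$ or $g\ge6$, so again $m\ge8q-32$.

Hence $m\ge4q-6$ for $q\le6$, and $m\ge8q-36$ for $q\ge7$. In both ranges (\ref{m}) gives $D\ge-28$. For $q\ge11$ it gives $D\ge(26q-274)/5>0$.
\end{proof}

\section{Higher dimension}

\begin{theorem}\label{high}
Let $X$ be a canonical variety of dimension $n\ge3$. Assume that $q\ge12n^5$, or that $n=3$ and $q\ge59$. Then
$$\vol(X)\ge(n+1)p_g+(n^2+2n-1)q-2n(n+2),$$
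with equality exactly for the extremal products.
\end{theorem}

By (\ref{harris}), the inequality then holds for all $q$ after lowering the constant term by an amount that depends only on $n$.

Take a smooth model on which the moving part $|M|$ of $|K_X|$ is free. Let $S$ be the intersection of $n-2$ general members of $|M|$. Put
$$r=p_g-n-1,\qquad d=M^n,\qquad d_0=(n+1)r+2,\qquad \epsilon=\vol(X)-d_0 .$$
Then $0\le d-d_0\le\epsilon$ and $D=\epsilon+2-c_n(q-1)$. Harris's genus bound \cite{H} for a nondegenerate surface of degree $d$ in $\PP^{r+2}$ can be written as
$$p_g(S)\le\pi(d):=\sum_{i\ge1}(i-1)\max\{0,\,d-1-ir\}.$$

\begin{lemma}\label{section}
With this notation:

{\rm (a)} $p_g(S)\ge\pi(d_0)+h^{2,0}(X)$.

{\rm (b)} $\vol(S)\le(n-1)^2\vol(X)$.

{\rm (c)} $h^{2,0}(X)\le n(2n+1)\epsilon$.
\end{lemma}

\begin{proof}
(a) By the Koszul complex and Kawamata--Viehweg vanishing, the map $H^0(K_X+(n-2)M)\to H^0(K_S)$ has cokernel $H^{n-2}(K_X)$, of dimension $h^{2,0}(X)$. Its image contains a copy of the space of forms of degree $n-1$ on the image of $S$ in $\PP^{r+2}$.

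A general zero-dimensional linear section of that surface imposes at least $jr+1$ conditions on forms of degree $j\le n-1$. So that space has dimension at least $\sum_{j=0}^{n-1}(n-j)(jr+1)=\pi(d_0)$.

(b) Let $Y$ be the intersection of $j-1$ general members of $|M|$, of dimension $k\ge3$. Then $K_Y-jM$ is effective. After blowing up $Y$, there is a semiample $\mathbb Q$-divisor $P\le K_Y$ that carries all sections of sufficiently divisible multiples of $K_Y$ (\cite{BCHM}). In particular $P-jM$ is $\mathbb Q$-effective.

Let $Y'\subset Y$ be cut by a further general member of $|M|$. Then $K_Y+Y'$ is $\mathbb Q$-linearly equivalent to an ample divisor plus an effective one not containing $Y'$. By Kawamata's extension theorem \cite[Theorem A]{Ka2}, the map $H^0(m(K_Y+Y'))\to H^0(mK_{Y'})$ is onto for $m\ge2$. Since $\frac{j+1}jK_Y-(K_Y+M)$ is $\mathbb Q$-effective and $Y'$ is general,
$$\vol(Y')\le\Bigl(\frac{j+1}j\Bigr)^{k-1}P^{k-1}M\le\frac{(j+1)^{k-1}}{j^k}\vol(Y).$$
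Apply this for $j=1,\dots,n-2$.

(c) If $d\le(2n+2)r+1$, only the terms with $i\le2n+1$ occur in $\pi(d)$. Then (a) gives $h^{2,0}\le\pi(d)-\pi(d_0)\le n(2n+1)(d-d_0)$.

Otherwise $\epsilon\ge(n+1)r\ge4$ and $\vol(X)\le2\epsilon+2$. Noether's inequality and (b) give
$$h^{2,0}\le p_g(S)\le(n-1)^2(\epsilon+1)+2\le n(2n+1)\epsilon .$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Let first $n=3$ and $q\ge59$. If there is a pencil of genus $\ge2$, apply Case 1 of Theorem \ref{three}. If not, $S$ has irregularity $q$ and its Albanese image is a surface. By (S3) and Lemma \ref{section},
$$\vol(X)\ge\tfrac14\vol(S)\ge\chi(\cO_S)\ge4r+7+h^{2,0}-q .$$
Hence $D\ge h^{2,0}-15q+21>q^2/4-15q+21>0$.

Now let $n\ge3$ and $q\ge12n^5$. We have $n(2n+1)c_n\le4n^4$. So by Lemma \ref{section}(c), $D>0$ as soon as $h^{2,0}\ge4n^4q$. By Theorem \ref{cdf} this holds unless there is a pencil $f:X\to B$ of genus $b\ge q/2$. Assume that there is one.

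Let $\eta_1,\dots,\eta_{q-b}$ span a complement of $f^*H^0(\omega_B)$ in $H^0(\Omega_X^1)$. These forms remain independent on a general fibre. So a relation $\sum f^*\beta_i\wedge\eta_i=0$ forces each $\beta_i$ to vanish at a general point of $B$. Therefore $h^{2,0}\ge b(q-b)$, and we are done if $q-b\ge8n^4$.

If $0<q-b<8n^4$, then $b-1\ge9n^5$. Corollary \ref{fib} gives $D\ge18n^6-8n^4c_n>0$. If $q=b$, the same Corollary gives $D\ge0$ and the equality case.
\end{proof}

\appendix
\section{Appendix. A relative Castelnuovo inequality}

For $n=2$ the next result is known (\cite{X}, \cite{Ko}). For $n=3$, Ohno \cite{O} and Barja \cite{Ba1} proved a version in which $\deg E$ is replaced by its lower bound $\chi(\cO_B)\chi(\cO_F)-\chi(\cO_X)$. Related bounds in all dimensions are in \cite{CTV}; we need one that is sharp for the smallest value of $p_g(F)$.

\begin{proposition}\label{slope}
Let $X$ be a smooth canonical variety of dimension $n\ge2$, and let $f:X\to B$ be a pencil of genus $b\ge2$ with general fibre $F$. Put $E=f_*\omega_{X/B}$. Blow up $X$ so that the image of $f^*E\to\omega_{X/B}$ is a line bundle $\cO(M)$. Then
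$$\vol(X)-2n(b-1)\vol(F)\ \ge\ M^n\ \ge\ (n+1)\deg E .$$
\end{proposition}

\begin{proof}
The bundles $f_*\omega_{X/B}^{\otimes m}$ are nef for $m\ge1$, by Fujita and Kawamata \cite{Ka1}. Take $m$ sufficiently divisible. On a suitable model, let $mP$ be the relative moving part of $mK_{X/B}$. Then $M$ and $P$ are nef, $M\le P\le K_{X/B}$ and $P^{n-1}F=\vol(F)$. Hence
$$\vol(X)\ge(P+f^*K_B)^n\ge M^n+2n(b-1)\vol(F).$$

For the second inequality, write $K_{X/B}=M+Z$ with $Z\ge0$. Put
$$d=M^n,\qquad \delta=M^{n-1}F,\qquad e=\deg E,\qquad r=p_g(F)-n .$$
The fibre $F$ is canonical, so $r\ge1$ and $\delta\ge nr+2$ by (\ref{harris}).

Let $G\to B$ be the Grassmann bundle of $(n-1)$-dimensional subspaces of the fibres of $E$. Denote by $\mathcal S$ and $\mathcal Q$ its universal subbundle and quotient, by $\phi$ the class of a fibre, and put $\eta=c_1(\mathcal S^*)$. Then $\mathcal Q$ has rank $r+1$ and $c_1(\mathcal Q)\equiv\eta+e\phi$.

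Let $I\subset X\times_BG$ be the zero scheme of $\mathcal S\to\cO(M)$. It is a Grassmann bundle over $X$, so it is smooth and irreducible, of codimension $n-1$. The projection $g:I\to G$ is generically finite of degree $\delta$. From $[I]=c_{n-1}(\mathcal S^*\otimes\cO(M))$ we get
$$g_*M\equiv d\phi+\delta\eta .$$
By adjunction the ramification divisor of $g$ has class $nM+Z+g^*\eta$. So its push-forward $\Delta$ satisfies
$$\Delta\equiv nd\,\phi+(n+1)\delta\,\eta+g_*Z .$$

\medskip\noindent\textbf{Claim.} \emph{The class
$$\frac{r+1}\delta\,g_*M-c_1(\mathcal Q)-\frac{r(r+1)}{2\delta(\delta-1)}\,\Delta$$
is $\mathbb Q$-effective.}

\smallskip
We may discard a subset of codimension two of $G$ and assume that $g$ is finite and flat. A general fibre of $g$ is a general zero-dimensional linear section of the canonical image of $F$. It consists of $\delta$ points of $\PP^r$ in linearly general position. So for each ordered $(r+1)$-tuple of distinct points $p_i$ in it, the evaluation map $\mathcal Q\to\bigoplus\cO(M)_{p_i}$ has nonzero determinant.

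Let $N$ be the number of such tuples. The product of the $N$ determinants is a nonzero section $s$ of
$$\mathrm{Nm}_g(\cO(M))^{\otimes N(r+1)/\delta}\otimes(\det\mathcal Q)^{\otimes-N}.$$

Near a general point of a component $\{t=0\}$ of $\Delta$, the cover is a disjoint union of polydiscs mapping by $t=z^k$. Each of them contributes $k-1$ to the multiplicity of $\Delta$. The determinant of a tuple is divisible by the product of the differences $z(p_i)-z(p_j)$, taken over its pairs that lie in a common polydisc. Each difference has order $1/k$ in $t$, so the $\binom k2$ pairs of one polydisc have total order $(k-1)/2$.

Each pair belongs to $Nr(r+1)/(\delta(\delta-1))$ tuples. Hence $\mathrm{div}(s)\ge N\frac{r(r+1)}{2\delta(\delta-1)}\Delta$, which proves the Claim.

\medskip
Every effective divisor on $G$ of numerical class $a\eta+c\phi$ has $c\ge0$. Indeed, the direct image of $\cO(a\eta)$ on $B$ is a direct summand of a tensor power of $E^*$. So the divisor gives a nonzero map from a tensor power of the nef bundle $E$ to a line bundle of degree $c$.

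Apply this to the class in the Claim, after adding the effective multiple of $g_*Z$ that cancels the term in $Z$. We obtain
$$e\le\frac{r+1}2\cdot\frac{2\delta-2-nr}{\delta(\delta-1)}\,d .$$
Put $l=nr+1$. Then $\delta(\delta-1)-l(2\delta-2-nr)=(\delta-l)(\delta-l-1)\ge0$. Since $d\ge0$, it follows that
$$e\le\frac{r+1}{2(nr+1)}\,d\le\frac d{n+1}.$$
\end{proof}

\begin{corollary}\label{fib}
Assume moreover that $n\ge3$, and let $D$ be as in {\rm(\ref{defD})}. Put $x=p_g(F)-n-1$ and $y=\vol(F)-nx-n-2$. Then $x,y\ge0$ and
$$D\ge\bigl(2n^2(b-1)-(n+1)b\bigr)x+2n(b-1)y-c_n(q-b).$$
If $q=b$, then $D\ge0$, with equality only for extremal products. If $q>b$, then $D\ge2n(b-1)-c_n(q-b)$.
\end{corollary}

\begin{proof}
The inequalities $x,y\ge0$ are (\ref{harris}) for $F$. Since $E$ is nef, a nonzero section of $E^*$ has no zeros. So $h^0(E^*)\le p_g(F)$, with equality only if $E$ is trivial. By Riemann--Roch,
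$$p_g=h^0(E\otimes\omega_B)=\deg E+(b-1)p_g(F)+h^0(E^*)\le\deg E+b\,p_g(F).$$
Substituting this in Proposition \ref{slope} gives the stated inequality. Its coefficient of $x$ is at least $2n(b-1)$.

Suppose that $x+y<1$. Then the canonical image $F_0$ of $F$ is a hypersurface of degree $n+2$ in $\PP^n$. All $n+1$ sections of $\omega_{F_0}=\cO(1)$ lift to $F$, and they generate $\omega_{F_0}$. So $F_0$ is normal with canonical singularities, and $q(F)=h^1(\cO_{F_0})=0$. Hence $q=b$. This proves the assertion for $q>b$.

Finally, suppose that $q=b$ and $D=0$. Then $x=y=0$, $E$ is trivial and $M^n=0$. So $|M|$ maps $X$ onto a variety of dimension $n-1$, which is the canonical image $F_0$ of every general fibre. Thus $X\to B\times F_0$ is birational. The curve $B$ is non-hyperelliptic because $X$ is canonical.
\end{proof}

\end{document}
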